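\documentclass[11pt,oneside]{amsart}
\usepackage{fullpage,amsthm,amssymb,amsmath,hyperref}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\fkp}{\mathfrak{p}}
\newcommand{\fkg}{\mathfrak{g}}
\newcommand{\fkk}{\mathfrak{k}}
\newcommand{\fks}{\mathfrak{s}}
\newcommand{\fkh}{\mathfrak{h}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\As}{\mathrm{As}}
\newcommand{\ov}{\overline}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theorem}[subsubsection]{Theorem}
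\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\numberwithin{equation}{subsection}

\title[The first moment of central derivatives]{The first moment of central derivatives in the arithmetic Gan--Gross--Prasad family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Pi$ be a cohomological conjugate selfdual cuspidal representation of $\GL_{n+1}$ over a CM field, where $n\geq 2$. We prove an asymptotic formula, with a power saving, for the average of $L'(\frac12,\Pi\times\sigma)$ over the cohomological $\sigma$ of fixed weight and growing conductor to which the arithmetic Gan--Gross--Prasad conjecture applies. Its two terms are given by the value and the derivative at $s=1$ of the adjoint $L$-function of $\Pi$. In the first part of the paper, we evaluate a period of $\Pi$ in two ways. This gives the formula up to an archimedean \emph{correction term}, made of central values for non-cohomological $\sigma$. In the second part, we determine this term by means of Hodge theory and a positivity argument. All interlacing weights are allowed, including the minimal one.
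\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The arithmetic Gan--Gross--Prasad conjecture \cite[\S 27]{GGP}, \cite{RSZ} extends the Gross--Zagier formula \cite{GZ} to the Shimura varieties of $\U(n)\times\U(n+1)$. It predicts that the height of the $(\Pi,\sigma)$-component of the diagonal cycle is a multiple of $L'(\frac12,\Pi\times\sigma)$. The arithmetic fundamental lemma \cite{Zha12}, \cite{Zha21} and the arithmetic transfer conjectures of Li, Rapoport and Zhang \cite{LRZ} are local steps towards this identity. The identity is meant to read off the heights of cycles from $L$-functions. For that purpose one also needs to know the size and the sign of the central derivatives.

For $n=1$ much is known. Non-vanishing theorems are due to Bump--Friedberg--Hoffstein \cite{BFH}, Murty--Murty \cite{MM} and Cornut--Vatsal \cite{CV}. Ricotta--Vidick \cite{RV} and Templier \cite{Tem} determined the average height of Heegner points. It grows like the logarithm of the discriminant, and its constant term contains the logarithmic derivative of a symmetric square $L$-function. The aim of the present paper is to prove a formula of this kind for the central derivatives in every rank $n\geq2$.

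Let $F/F_0$ be a CM extension. Let $\Pi$ be a cohomological conjugate selfdual cuspidal representation of $\GL_{n+1}(\BA_F)$, with arbitrary ramification. We let $\sigma$ run through a family $\CF_k$ of conjugate selfdual cuspidal representations of $\GL_n(\BA_F)$, defined by three kinds of conditions, cf. Definition \ref{def:family}.
\begin{itemize}
\item At infinity, $\sigma$ is cohomological of a fixed weight which interlaces the weight of $\Pi$.
\item At each place of a finite set $S$, it is either unramified or of a fixed supercuspidal type.
\item At a split prime $\fkp$ of norm $q$, both $\sigma$ and its central character have conductor $\fkp^k$.
\end{itemize}
Outside $T=S\cup\{\fkp\}$ everything is unramified. The root number of $\Pi\times\sigma$ is constant in the family. When it is $-1$, the pairs $(\Pi,\sigma)$ are of the kind considered in the arithmetic Gan--Gross--Prasad conjecture, with coefficients if the weights are not minimal.

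\begin{theorem}\label{thm:main}
Let $n\geq 2$, and assume that the root number of the family is $-1$. There are constants $C>0$, $c\in\BR$ and $\delta>0$ such that, as $k\to\infty$,
\[
\sum_{\sigma\in\CF_k}\frac{(L^T)'(\frac12,\Pi\times\sigma)}{L(1,\sigma,\Ad)}
=C\,q^{nk}L^T(1,\Pi,\Ad)\Big((n+1)\log q^k+2\,\frac{(L^T)'(1,\Pi,\Ad)}{L^T(1,\Pi,\Ad)}+c+O(q^{-\delta k})\Big).
\]
The constant $C$ depends only on the family. The constant $c$ depends only on the family and on the local components $\Pi_v$ for $v\in T$.
\end{theorem}

In particular, the average is positive for large $k$. This is the sign predicted by the Riemann hypothesis, and also by the Hodge index conjecture for heights. If the arithmetic Gan--Gross--Prasad formula is granted, the theorem expresses the subleading term of the adjoint $L$-function as a limit of heights of diagonal cycles. This should be compared with the non-Artinian analogue of the averaged Colmez formula proposed by R.~Chen, W.~Lu and W.~Zhang.

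\begin{corollary}\label{cor:main}
Assume that $n$ is even, or that $\Pi$ is an unramified twist of the Steinberg representation at some inert place. Then in every weight interlacing that of $\Pi$ there is a family of root number $-1$. For all large $k$, the set $\CF_k$ contains a representation $\sigma$ with
\[
L(\tfrac12,\Pi\times\sigma)=0,\qquad L'(\tfrac12,\Pi\times\sigma)>0 .
\]
\end{corollary}

As an illustration, let $E/\BQ$ be an elliptic curve without complex multiplication, let $F$ be imaginary quadratic, and let $\Pi$ correspond to $\mathrm{Sym}^nE$ over $F$, cf. \cite{NT}. Only the minimal weight interlaces the weight of $\Pi$. The corollary applies when $n$ is even, and also when $E$ has multiplicative reduction at a prime inert in $F$. For $n=2$, the predicted cycle is a curve in the product of a Picard modular surface with a modular or Shimura curve.

For central \emph{values} in higher rank, averages have been evaluated by Nelson--Venkatesh \cite{NV} and Michel--Ramakrishnan--Yang \cite{MRY} for unitary groups, and by Jana--Nunes \cite{JN} and L.~Yang \cite{Yang} for general linear groups. These works express the central value by a period whose square has a sign. Nothing of the kind is available for the derivative, and we know of no earlier formula for its average in a cohomological family of arbitrary rank.

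Let us explain the proof. We integrate a cusp form in $\Pi$ over $\GL_n(F_0)\bs\GL_n(\BA_{F_0})$, against a quadratic character times $|\det|^s$. This period is the $\Pi$-part of the linear side of the Jacquet--Rallis trace formula. We produce the conductor $\fkp^k$ by a unipotent translation, a device that we take from \cite{Ven} and \cite{JN}. The translated period is then evaluated by Siegel's mean value formula.

The main difficulty lies at infinity. We use a test vector coming from cohomology, which plays the role of the Gaussian test functions of \cite{RSZ}. It removes the non-cohomological $\sigma$ at $s=0$, but not to first order in $s$. We therefore obtain an identity of the shape
\[
\text{derivative of the period}=\sum_{\sigma\text{ cohomological}}(*)\,L'(\tfrac12,\Pi\times\sigma)+\sum_{\sigma\text{ not cohomological}}(*)\,\frac{L(\frac12,\Pi\times\sigma)}{\Delta(\sigma_\infty)},
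\]
where $\Delta$ is the Hodge Laplacian. The second sum is an analogue of the correction terms in the arithmetic transfer conjectures. The main term gains only a factor $\log q^k$, so this sum has to be estimated without any loss. We do this by combining the heat flow with Lapid's theorem that the central values are non-negative. The argument is modeled on the Laplace principle in the theory of large deviations.

We point out the limits of the result. We prove nothing about heights, nor about the conjectures of \cite{LRZ}. We require $\sigma$ to be supercuspidal at one place at least, and at all places that ramify in $F$. The method does not apply when $n=1$.

The paper has two parts. In part 1, \S\ref{s:family} defines the family and recalls the global results that we use. The period is evaluated in \S\ref{s:geo} and expanded spectrally in \S\ref{s:spec}. The test vectors at the finite places are chosen in \S\ref{s:finite}. In part 2, \S\ref{s:arch} constructs the archimedean test vector, \S\ref{s:corr} determines the correction term, and \S\ref{s:proof} completes the proofs.

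\section{Notations}

Let $n\geq2$. Let $F_0$ be a totally real number field with adele ring $\BA$. Let $F$ be a totally imaginary quadratic extension of $F_0$, with quadratic character $\eta$. We write $|\cdot|$ and $|\cdot|_F$ for the idele norms, so that $|x|_F=|x|^2$ for $x\in\BA^\times$. We fix non-trivial characters $\psi_0$ of $\BA/F_0$ and $\psi$ of $\BA_F/(F+\BA)$. We view $\psi$ in the usual way as a generic character of the upper triangular unipotent matrices. The letter $v$ denotes a place of $F_0$.

Put $G=\Res_{F/F_0}\GL_n$ and $H=\GL_{n,F_0}$. Both are embedded in $\Res_{F/F_0}\GL_{n+1}$ by $g\mapsto\diag(g,1)$. Let $N\subset P\subset G$ be the upper triangular unipotent subgroup and the mirabolic subgroup, and let $N_H$, $P_H$ be their intersections with $H$. We write $G_v=G(F_{0,v})$, etc., and $[H]=H(F_0)\bs H(\BA)$. We put $\chi=\eta^{n+1}\circ\det$. For a column vector $x$ of length $n$, let $u(x)=\left(\begin{smallmatrix}1_n&x\\0&1\end{smallmatrix}\right)$. Let $e_n$ be the last standard basis vector.

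Haar measures are fixed once and for all. The symbol $\boxplus$ denotes normalized parabolic induction. Global $L$-functions are Euler products over the finite places, and a superscript $T$ removes the factors in $T$. Archimedean representations are identified with their spaces of smooth vectors.

\part{The period and its two expansions}

\section{The family}\label{s:family}

\subsection{Hermitian representations}\label{ss:herm}
A unitary cuspidal representation $\pi$ of $\GL_m(\BA_F)$ is called \emph{hermitian} if the Asai $L$-function $L(s,\pi,\As\otimes\eta^{m+1})$ has a pole at $s=1$. Then $\pi$ is conjugate selfdual, and its central character is trivial on $\BA^\times$, cf. \cite{Fli}. A cohomological conjugate selfdual cuspidal representation is hermitian, cf. \cite[\S2.5]{Mok}. We put $L(s,\pi,\Ad)=L(s,\pi,\As\otimes\eta^m)$. Thus, place by place,
\begin{equation}\label{eq:factor}
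L(s,\pi\times\pi^\vee)=L(s,\pi,\As\otimes\eta^{m+1})\,L(s,\pi,\Ad).
\end{equation}
We use the following known facts about hermitian representations.
\begin{itemize}
\item[(H1)] The function $L(s,\pi,\Ad)$ is holomorphic and polynomially bounded in $\Re s\geq\frac12$, and $L(1,\pi,\Ad)>0$, cf. \cite{GrS}, \cite{GeS}.
\item[(H2)] The local components of $\pi$ are generic and unitary, with exponents at most $\frac12-\frac1{m^2+1}$ in absolute value, cf. \cite[\S3]{MS}. If $\pi$ is cohomological, they are tempered, cf. \cite{Car}.
\item[(H3)] (Lapid) If $\Pi$ and $\sigma$ are hermitian, of ranks $n+1$ and $n$, then the completed $L$-function of $\Pi\times\sigma$ is non-negative at $s=\frac12$, cf. \cite{Lap}, comp. also \cite[\S1]{Zha14}.
\end{itemize}

From now on $\Pi$ is a cohomological hermitian representation of $\GL_{n+1}(\BA_F)$. For hermitian $\sigma$, each factor $L(s,\Pi_v\times\sigma_v)$ is real for real $s$. By (H2) it has no pole on $[\frac12,\infty)$, hence it is positive there. Therefore (H3) also holds for partial $L$-functions.

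\subsection{Local conditions}\label{ss:local}
For $v\mid\infty$, identify $F_v$ with $\BC$ and write $\Pi_v=\boxplus_{i=1}^{n+1}(z/\bar z)^{a_{v,i}}$, with decreasing $a_{v,i}\in\frac n2+\BZ$. We fix numbers $b_{v,j}\in\frac{n-1}2+\BZ$ which \emph{interlace} them,
\[
a_{v,1}>b_{v,1}>a_{v,2}>\dots>b_{v,n}>a_{v,n+1}.
\]
Let $\sigma_0=\bigotimes_{v\mid\infty}\boxplus_{j=1}^n(z/\bar z)^{-b_{v,j}}$, a tempered representation of $G_\infty=G(F_0\otimes\BR)$.

Let $S$ be a finite set of places, containing the archimedean ones, outside of which $F/F_0$, $\Pi$, $\psi_0$ and $\psi$ are unramified. At each finite $v\in S$ we impose one of the following conditions on $\sigma_v$.
\begin{itemize}
\item[(a)] The place $v$ is unramified in $F$, and $\sigma_v$ is unramified.
\item[(b)] The place $v$ is not split, and $\sigma_v$ is a given $(H_v,\chi)$-distinguished supercuspidal representation $\tau_v$.
\item[(c)] The place $v$ splits as $w\bar w$, and $\sigma_w$ is an unramified twist of a given unitary supercuspidal representation $\tau_w$.
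\end{itemize}
We assume that (b) or (c) occurs at least once. A supercuspidal representation is $(H_v,\chi)$-distinguished if and only if its parameter is conjugate selfdual of sign $(-1)^{n+1}$, cf. \cite{Kab}. Such parameters exist at every non-split finite place. Indeed, take an extension $E_0/F_{0,v}$ of degree $n$ not containing $F_v$, put $E=E_0F_v$, and induce a character $\theta$ of $E^\times$ in general position with
\begin{equation}\label{eq:theta}
\theta|_{E_0^\times}=\eta_{E/E_0}^{n+1}.
\end{equation}

Finally, let $\fkp\notin S$ be a prime which splits in $F$. Let $O$ be the ring of integers of $F_{0,\fkp}$, with uniformizer $\varpi$ and residue field of size $q$. Put $T=S\cup\{\fkp\}$. For $k\geq2$, the condition at $\fkp=w\bar w$ is the following.
\begin{itemize}
\item[(d$_k$)] $\sigma_w=\theta\boxplus\rho_0$, where $\theta$ is a character of conductor exponent $k$ and $\rho_0$ is unramified.
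\end{itemize}

\begin{definition}\label{def:family}
Let $\widetilde\CF_k$ be the set of hermitian representations of $\GL_n(\BA_F)$ which are unramified outside $T$ and satisfy the chosen conditions at the finite places of $T$. Let $\CF_k$ be the finite subset of those with $\sigma_\infty\simeq\sigma_0$.
\end{definition}

\subsection{The root number}

\begin{lemma}\label{lem:sign}
\begin{itemize}
\item[(i)] The sign $\varepsilon(\frac12,\Pi\times\sigma)$ for $\sigma\in\CF_k$ is determined by $\Pi$, $\sigma_0$ and the conditions at $S$. We call it the root number of the family.
\item[(ii)] Under the hypothesis of Corollary \ref{cor:main}, one can choose $S$ and the conditions at $S$ so that this root number is $-1$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We compute with $\psi$. Split places contribute $1$, since $\psi$ is trivial on $\BA$. At an inert place where $\sigma_v$ is unramified, its central character is trivial. The contribution is then $\varepsilon(\frac12,\Pi_v,\psi_v)^n$, which is $1$ if $v\notin S$. At all other places $\sigma_v$ is prescribed.

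(ii) Let $v$ be inert. The unramified quadratic twist of the parameter of $\Pi_v\times\sigma_v$ is conjugate orthogonal, so it has root number $1$ by \cite[Prop. 5.2]{GGP}. Hence the contribution of $v$ is $(-1)^a$, where $a$ is the conductor exponent of $\Pi_v\times\sigma_v$. It suffices to find one inert place at which $a$ takes both parities.

If $n$ is even, we add to $S$ an inert place $v\nmid n$. Condition (a) gives $a=0$. In \eqref{eq:theta} take $E_0$ totally ramified and $\theta$ of conductor exponent $2$. The induced parameter has slope $1/n$, so it is irreducible of conductor exponent $n+1$. Thus (b) gives $a=(n+1)^2$.

If $n$ is odd, we use the Steinberg place. Condition (a) gives $a=n^2$, and (b) gives a multiple of $n+1$.
\end{proof}

\section{The geometric side}\label{s:geo}

In this section we define the period and determine its asymptotic behavior.

\subsection{The period}
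Let $\Phi=\Phi_\infty\otimes\Phi_f\in\Pi$ be a cusp form with Whittaker function $W_\infty\prod_{v\nmid\infty}W_v$, where $W_v$ is spherical with $W_v(1)=1$ for $v\notin T$. In products over $T$, we treat the archimedean places as a single place $\infty$. We keep $\Phi_f$ fixed and let $\Phi_\infty$ vary. We write $\|\Phi_\infty\|$ for a Sobolev norm on $\Pi_\infty$, of a fixed order which is large enough for the estimates of this section. Implied constants in this section do not depend on $\Phi_\infty$.

Put $u_k=u(\varpi^{-k}e_n)\in\GL_{n+1}(F_{0,\fkp})$, and define
\begin{equation}\label{eq:M}
M_k(s,\Phi_\infty)=q^{(n+1)ks}\int_{[H]}\Phi(hu_k)\chi(h)|\det h|_F^s\,dh .
\end{equation}
The restriction of a cusp form to $G(F_0)\bs G(\BA)$ decreases rapidly, so this is an entire function of $s$. For $t>0$, let $[H]^t$ be the locus $|\det h|=t$. Its volume is finite and independent of $t$. Put
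\[
I(t,\Phi)=\int_{[H]^t}\Phi(h)\chi(h)\,dh,\qquad I_U(t,\Phi)=\int_{[H]^t}\int_{F_0^n\bs\BA^n}\Phi(u(x)h)\chi(h)\,dx\,dh ,
\]
where $dx$ is the probability measure. The integral in \eqref{eq:M} equals $\int_0^\infty I(t,u_k\Phi)\,t^{2s}\,d^\times t$.

\subsection{The main term}
For $v\in T$ put
\[
\Lambda_v(s,W_v)=\int_{N_{H,v}\bs H_v}W_v(h)\chi(h)|\det h|_F^s\,dh .
\]
This converges for $\Re s>-\frac12$, since $\Pi_v$ is tempered. Also put
\[
\CL(s)=L^T(s,\Pi,\Ad)\big/L^T((n+1)s,\eta^{n+1}).
\]

\begin{lemma}\label{lem:main}
We have $I_U(t,\Phi)\ll t^{1/2}\|\Phi_\infty\|$. For $\Re s>-\frac14$,
\begin{equation}\label{eq:Lambda}
\Lambda(s,\Phi):=\int_0^\infty I_U(t,\Phi)\,t^{2s}\,d^\times t=C_0\,\CL(1+2s)\prod_{v\in T}\Lambda_v(s,W_v),
\end{equation}
where $C_0>0$ depends only on the measures.
\end{lemma}

\begin{proof}
For large $\Re s$, the integral is the mirabolic integral of Flicker \cite{Fli}. It unfolds to the integral of $W\chi|\det|_F^s$ over $N_H(\BA)\bs H(\BA)$, and the unramified computation of loc.~cit. gives \eqref{eq:Lambda}.

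By (H1), the function $\CL(1+2s)$ is holomorphic and polynomially bounded for $\Re s\geq-\frac14$. Note that its denominator is evaluated in the region of absolute convergence, because $n\geq2$. The finite local factors are bounded on vertical strips in this region. Integration by parts along the center of $H_\infty$ shows that $\Lambda_\infty(s,W_\infty)$ decays faster than any given power of $|s|$, with a constant bounded by a Sobolev norm. We apply Mellin inversion and move the contour to $\Re s=-\frac14$. This gives the bound on $I_U$, and hence \eqref{eq:Lambda} in the stated range.
\end{proof}

\subsection{Equidistribution}

\begin{lemma}\label{lem:siegel}
For all $t>0$ and $k\geq0$,
\[
I(t,u_k^{\pm1}\Phi)-I_U(t,\Phi)\ll q^{-nk}\,t^{-1}\,\|\Phi_\infty\| .
\]
\end{lemma}

\begin{proof}
For a row vector $\xi\in F_0^n$, put $\Phi_\xi(h)=\int_{F_0^n\bs\BA^n}\Phi(u(x)h)\psi_0(-\xi x)\,dx$. Since $hu(y)=u(hy)h$, we have
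\begin{equation}\label{eq:fourier}
\Phi(hu(y))=\sum_{\xi}\Phi_\xi(h)\,\psi_0(\xi hy),\qquad y\in\BA^n .
\end{equation}
The form $\Phi$ is invariant under $u(y)$ for $y$ in a compact open subgroup of $\BA_f^n$. Its archimedean derivatives are bounded by Sobolev norms of $\Phi_\infty$. Therefore
\[
|\Phi_\xi(h)|\ll\|\Phi_\infty\|\,f(\xi h),
\]
where $f$ is the product of a fixed integrable function $(1+|x_\infty|)^{-B}$ with the characteristic function of a fixed compact open subgroup of $\BA_f^n$.

Take $y=\pm\varpi^{-k}e_n$ in \eqref{eq:fourier} and integrate against $\chi$ over $[H]^t$. The term $\xi=0$ gives $I_U(t,\Phi)$. Choose $a\geq1$ such that $\Phi$ is invariant under $1+\varpi^aM_n(O)\subset H_\fkp$. We replace $h$ by $h\kappa$ and average over $\kappa$ in this group. Then $\kappa e_n$ is uniformly distributed in $e_n+\varpi^aO^n$. Hence the average of $\psi_0(\xi h\kappa y)$ vanishes unless $\xi h_\fkp\in\varpi^{k-a}O^n$.

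Let $f_k$ be the function $f$, cut off by this last condition. By the mean value formula of Siegel and Weil, which holds as $n\geq2$,
\[
\int_{[H]^t}\sum_{\xi\neq0}f_k(\xi h)\,dh\ll t^{-1}\int_{\BA^n}f_k(x)\,dx\ll t^{-1}q^{-nk}.\qedhere
\]
\end{proof}

For small $t$ we use a symmetry. Let $j\in\GL_{n+1}(F_{0,\fkp})$ be the matrix $\diag\big(1_{n-1},\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)\big)$, and put $\Phi^*(g)=\Phi({}^t(gj)^{-1})$. This is a factorizable vector of $\Pi^\vee$, whose local components are determined by those of $\Phi$. Since $\Pi^\vee$ is the Galois conjugate of $\Pi$, the two preceding lemmas apply to $\Phi^*$, with the same function $\CL$.

\begin{lemma}\label{lem:dual}
For large $k$, we have $I(t,u_k\Phi)=I(q^{-(n+1)k}t^{-1},u_k^{-1}\Phi^*)$.
\end{lemma}

\begin{proof}
For $x=\varpi^{-k}$,
\[
\begin{pmatrix}1&0\\-x&1\end{pmatrix}=\begin{pmatrix}x^{-1}&0\\0&x\end{pmatrix}\begin{pmatrix}1&-x\\0&1\end{pmatrix}\begin{pmatrix}0&1\\-1&0\end{pmatrix}\begin{pmatrix}1&-x^{-1}\\0&1\end{pmatrix}.
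\]
Hence ${}^tu_k^{-1}=\varpi^{-k}\,h_k\,u_k^{-1}\,j\,u(-\varpi^ke_n)$, where $h_k=\diag(\varpi^k,\dots,\varpi^k,\varpi^{2k})\in H_\fkp$. The scalar $\varpi^{-k}$ acts trivially on $g\mapsto\Phi({}^tg^{-1})$, and for large $k$ so does the last factor. Now substitute $h\mapsto{}^th^{-1}$, and then $h\mapsto hh_k^{-1}$. We have $|\det h_k|=q^{-(n+1)k}$, and $\chi$ is quadratic and trivial at $\fkp$. The lemma follows.
\end{proof}

\begin{proposition}\label{prop:geo}
For large $k$ and $|s|\leq\frac18$,
\[
M_k(s,\Phi_\infty)=q^{(n+1)ks}\Lambda(s,\Phi)+q^{-(n+1)ks}\Lambda(-s,\Phi^*)+O\big(q^{-k/2}\|\Phi_\infty\|\big).
\]
In particular, $M_k(0,\Phi_\infty)\ll\|\Phi_\infty\|$, uniformly in $k$.
\end{proposition}

\begin{proof}
Put $t_0=q^{-(n+1)k/2}$. Applying Lemma \ref{lem:dual} in the range $t<t_0$, we obtain
\[
M_k(s,\Phi_\infty)=\int_{t_0}^\infty I(t,u_k\Phi)\,(t/t_0)^{2s}\,d^\times t+\int_{t_0}^\infty I(t,u_k^{-1}\Phi^*)\,(t/t_0)^{-2s}\,d^\times t .
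\]
We replace $I$ by $I_U$ in both integrals. By Lemma \ref{lem:siegel}, the error is $O(q^{-nk}t_0^{-1}\|\Phi_\infty\|)$. We then extend both integrals to $(0,\infty)$. By Lemma \ref{lem:main}, the error is $O(t_0^{1/2}\|\Phi_\infty\|)$. Finally, $q^{-nk}t_0^{-1}=q^{-(n-1)k/2}$ and $t_0^{1/2}=q^{-(n+1)k/4}$ are both at most $q^{-k/2}$.
\end{proof}

\section{The spectral side}\label{s:spec}

\subsection{Local weights}\label{ss:weights}
Let $\sigma$ be an irreducible generic unitary representation of $G_v$. The Whittaker model $\CW(\ov\sigma,\psi)$ of its complex conjugate carries the scalar product $\int_{N_v\bs P_v}W'\ov{W''}$, which is $G_v$-invariant by \cite{Ber}, \cite{Bar}. It also carries the non-zero continuous linear form
\[
\beta(W')=\int_{N_{H,v}\bs P_{H,v}}W'(p)\chi(p)\,dp .
\]
We call $\sigma$ \emph{relevant} if $\beta$ is $(H_v,\chi)$-equivariant. The local components of hermitian representations are relevant, by the factorization of the global period \cite[Prop. 3.2]{Zha14}.

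Let $K\subset G_\infty$ be the product of the groups $\U(n)$. Let $W\in\CW(\Pi_v,\psi)$, assumed to be $K$-finite if $v=\infty$. For $s$ near $0$ we put
\begin{equation}\label{eq:pr}
\pr_{\sigma,s}W=\sum_{W'}\Big(\int_{N_v\bs G_v}W(g)\ov{W'(g)}\,|\det g|_F^s\,dg\Big)W',\qquad J_v(\sigma,s;W)=\beta(\pr_{\sigma,s}W).
\end{equation}
Here $W'$ runs through an orthonormal basis of $\CW(\ov\sigma,\psi)$ adapted to the types of a maximal compact subgroup, so that the sum is finite. The integrals are the local Rankin--Selberg integrals for $\Pi_v\times\sigma$ at $\frac12+s$. They converge since $\Pi_v$ is tempered, and they do not all vanish at $s=0$, cf. \cite{Jac}. Thus $\pr_{\sigma,s}$ intertwines $\Pi_v\otimes|\det|_F^s$ with $\ov\sigma$, and $\pr_{\sigma,0}\neq0$.

\subsection{The spectral expansion}

\begin{proposition}\label{prop:spec}
Assume that $\Phi_\infty$ is $K$-finite. Assume also that for some finite $v\in S$ the vector $W_v$ lies in a supercuspidal Bernstein component of $\Pi_v|_{G_v}$. Then $M_k(s,\Phi_\infty)=\sum_\sigma M_{k,\sigma}(s,\Phi_\infty)$, where $\sigma$ runs through the hermitian representations of $\GL_n(\BA_F)$ unramified outside $T$. The terms are entire, and near $s=0$
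\[
M_{k,\sigma}(s,\Phi_\infty)=C_1\,q^{(n+1)ks}\,\frac{L^T(\frac12+s,\Pi\times\sigma)}{L^T(1,\sigma,\Ad)}\,J_\fkp(\sigma_\fkp,s;u_kW_\fkp)\prod_{v\in S}J_v(\sigma_v,s;W_v),
\]
with $C_1>0$ independent of $\Pi$, $\sigma$ and $k$. Moreover, there is an exponent $A$, independent of $\Phi_\infty$, such that
\begin{equation}\label{eq:crude}
\sum_\sigma|M_{k,\sigma}(s,\Phi_\infty)|\ll_{\Phi_\infty}e^{Ak},\qquad|s|\leq1 .
\end{equation}
In particular, the expansion may be differentiated term by term at $s=0$.
\end{proposition}

\begin{proof}
Put $f_s(g)=\int_{F_0^\times\bs\BA^\times}\Phi(zgu_k)|\det zg|_F^s\,dz$, where $z$ runs through the center of $H$. This is a rapidly decreasing function on $\BA^\times G(F_0)\bs G(\BA)$. It is cuspidal, because $W_v$ has zero image in every proper Jacquet module of $\Pi_v|_{G_v}$. The integral in \eqref{eq:M} is the Flicker--Rallis period
\[
\mathcal P(f_s)=\int_{\BA^\times H(F_0)\bs H(\BA)}f_s(h)\chi(h)\,dh .
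\]
Write $f_s=\sum_\sigma f_{s,\sigma}$ with $f_{s,\sigma}\in\ov\sigma$. The form $\mathcal P$ vanishes on $\ov\sigma$ unless $\sigma$ is hermitian \cite{Fli}. The coefficients of $f_{s,\sigma}$ in an orthonormal basis are global Rankin--Selberg integrals. They factor as $L^T(\frac12+s,\Pi\times\sigma)$ times the integrals in \eqref{eq:pr}.

By \cite[Prop. 3.1 and 3.2]{Zha14}, the following holds up to positive constants independent of $\sigma$. The Petersson product is $\Res_{s=1}L^T(s,\sigma\times\sigma^\vee)$ times the local scalar products at $T$, and $\mathcal P$ is $\Res_{s=1}L^T(s,\sigma,\As\otimes\eta^{n+1})$ times the local forms $\beta$ at $T$. With \eqref{eq:factor}, this gives the formula for $M_{k,\sigma}=q^{(n+1)ks}\mathcal P(f_{s,\sigma})$.

For \eqref{eq:crude}, choose complex numbers $\epsilon_\sigma$ of modulus one such that $\sum_\sigma|\mathcal P(f_{s,\sigma})|=\mathcal P(f')$, where $f'=\sum_\sigma\epsilon_\sigma f_{s,\sigma}$. Then $f'$ is cuspidal, and it has the same level and the same $L^2$-Sobolev norms as $f_s$. The level is bounded by a fixed power of $q^k$. So are these norms, by the rapid decay of $\Phi$ and its derivatives. The Sobolev inequality for cuspidal functions, which is polynomial in the level \cite[\S2.4]{MV}, now bounds $\sup|f'|$. The last assertion follows from Vitali's theorem.
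\end{proof}

\subsection{The local Plancherel formula}
Let $v$ be non-split, or $v=\infty$. We recall a theorem of Beuzart-Plessis \cite[Prop. 2.14.2, Cor. 3.5.1, Thm. 4.2.2]{BP1}, twisted by a character of $G_v$ which extends $\chi$. For $f\in C_c^\infty(G_v)$ and tempered $\sigma$, put $f^\vee(g)=f(g^{-1})$ and
\[
W_f(g,h)=\int_{N_v}f(g^{-1}uh)\ov{\psi(u)}\,du,\qquad W_{f,\sigma}(g,h)=\sum_{W'}\ov{W'(g)}\,(\ov\sigma(f^\vee)W')(h).
\]
Then $W_{f,\sigma}$ is a Schwartz function of $\sigma$, with values in the tempered Whittaker functions of $(g,h)$. The tempered representations which are standard base changes from $\U(n)$ are relevant. They carry a positive measure $\mu_v$, a multiple of the Plancherel measure of $L^2(H_v\bs G_v,\chi)$, such that
\begin{equation}\label{eq:BP}
\int_{N_{H,v}\bs H_v}W_f(g,h)\chi(h)\,dh=\int\beta(W_{f,\sigma}(g,\cdot))\,d\mu_v(\sigma).
\end{equation}
The base changes of discrete series have positive mass. This applies to $\sigma_0$, and to the representations $\tau_v$ of condition (b).

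\begin{lemma}\label{lem:planch}
For $W$ as in \S\ref{ss:weights}, we have $\Lambda_v(0,W)=\int J_v(\sigma,0;W)\,d\mu_v(\sigma)$.
\end{lemma}

\begin{proof}
The vector $W$ is a finite sum of vectors $\Pi_v(f^\vee)W_1$ with $f\in C_c^\infty(G_v)$; for $v=\infty$ this is the theorem of Dixmier--Malliavin. Integrate \eqref{eq:BP} against $W_1(g)$ over $N_v\bs G_v$. Since $\Pi_v$ is tempered, $W_1|_{G_v}$ is a Harish-Chandra Schwartz function modulo $N_v$. So the integrals converge absolutely and may be interchanged. It remains to note that
\[
\int W_1(g)W_f(g,h)\,dg=(\Pi_v(f^\vee)W_1)(h),\qquad\int W_1(g)W_{f,\sigma}(g,\cdot)\,dg=\pr_{\sigma,0}(\Pi_v(f^\vee)W_1).\qedhere
\]
\end{proof}

\section{Test vectors at the finite places}\label{s:finite}

Let $v$ be finite. The quantities $J_v$ and $\Lambda_v$ depend only on $W_v|_{G_v}$. By the theory of the Kirillov model, this restriction determines $W_v$, and it can be any element of $C_c^\infty(N_v\bs G_v,\psi)$, cf. \cite{Ber}.

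At a split place $v=w\bar w$ we take $W_v|_{G_v}=V\otimes\ov V$. For $\sigma_v=\sigma_w\boxtimes\ov{\sigma_w}$, the form $\beta$ is the scalar product. Hence
\begin{equation}\label{eq:split}
J_v(\sigma_v,0;W_v)=\|\pr_{\sigma_w,0}V\|^2,\qquad\Lambda_v(0,W_v)=\int|V|^2 .
\end{equation}
In this section $\sigma_v$ is a local component of a hermitian representation.

\subsection{The places in $S$}

\begin{lemma}\label{lem:S}
For each finite $v\in S$ there are a vector $W_v$ and a constant $c_v>0$ with the following properties.
\begin{itemize}
\item[(i)] If $\sigma_v$ satisfies the condition at $v$, then $J_v(\sigma_v,0;W_v)=c_v\,L(1,\sigma_v,\Ad)^{-1}$. Otherwise $J_v(\sigma_v,s;W_v)=O(s^2)$.
\item[(ii)] $\Lambda_v(0,W_v)>0$.
\item[(iii)] In cases {\rm (b)} and {\rm (c)}, the vector $W_v$ lies in a supercuspidal Bernstein component for $G_v$.
\end{itemize}
The restriction $W_v|_{G_v}$ does not depend on $\Pi$.
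\end{lemma}

\begin{proof}
(a) Choose a diagonal $t\in P_{H,v}$ such that the character $u\mapsto\psi(tut^{-1})$ is unramified. Let $W_v|_{G_v}$ be supported on $N_vt\,\GL_n(O_{F_v})$, with $W_v(ut\kappa)=\chi(t)\psi(u)$. Then (ii) is clear, and $J_v$ vanishes identically unless $\sigma_v$ is unramified. In that case only the spherical vector $W'$ contributes to \eqref{eq:pr}. Normalize it by $W'(t)=1$. By the unramified computations in \cite[\S3]{Zha14}, we have $\chi(t)\beta(W')=L(1,\sigma_v,\As\otimes\eta^{n+1})$ and $\|W'\|^2=L(1,\sigma_v\times\sigma_v^\vee)$, up to positive constants. Now use \eqref{eq:factor}.

(b) The map $\pr_{\tau_v,0}$ is surjective on $C_c^\infty(N_v\bs G_v,\psi)$. So there is a function $V$ in the Bernstein component of $\ov{\tau_v}$ with $J_v(\tau_v,0;V)=L(1,\tau_v,\Ad)^{-1}$. This component has finitely many conjugate selfdual points. Let $z$ be an element of the Bernstein center which is $1$ at $\ov{\tau_v}$ and $0$ at the others. Then $W_v=z^2V$ satisfies (i) and (iii). Property (ii) follows from Lemma \ref{lem:planch}.

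(c) Let $V$ be the restriction to $|\det|=1$ of a Whittaker function of $\ov{\tau_w}$ which is non-zero at $1$. It has compact support modulo the unipotent subgroup, and it lies in the Bernstein component of $\ov{\tau_w}$. The number $\|\pr_{\sigma_w,0}V\|^2$ is positive for $\sigma_w=\tau_w$. Like $L(1,\sigma_v,\Ad)$, it is unchanged by unitary unramified twists. Now use \eqref{eq:split}.
\end{proof}

\subsection{The place $\fkp$}
Let $V_0$ be supported on the elements $u\kappa$ with $u$ upper triangular unipotent, $\kappa\in\GL_n(O)$ and $\kappa_{nn}\in O^\times$, and put $V_0(u\kappa)=\psi_w(u)$. Let $W_\fkp|_{G_\fkp}=V_0\otimes\ov{V_0}$. Then $\Lambda_\fkp(0,W_\fkp)>0$ by \eqref{eq:split}.

\begin{lemma}\label{lem:p}
Let $k\geq2$. If $\sigma_\fkp$ satisfies {\rm (d$_k$)}, then
\[
J_\fkp(\sigma_\fkp,0;u_kW_\fkp)=c_\fkp\,q^{-nk}\,L(1,\sigma_\fkp,\Ad)^{-1},
\]
with $c_\fkp>0$ independent of $k$ and $\sigma_\fkp$. Otherwise $J_\fkp(\sigma_\fkp,s;u_kW_\fkp)=0$ for all $s$.
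\end{lemma}

\begin{proof}
The vector $u_kW_\fkp$ restricts to $V_k\otimes\ov{V_k}$, where $V_k(g)=V_0(g)\psi_w(\varpi^{-k}g_{nn})$. This function is right invariant under
\[
K'=\{\kappa\in\GL_n(O)\mid\kappa e_n\equiv e_n\bmod\varpi^k\}=d\,K_1(\varpi^k)\,d^{-1},\qquad d=\diag(\varpi^k,\dots,\varpi^k,1),
\]
where $K_1(\varpi^k)$ is the group of newform theory \cite{JPSS}. The average of $V_k$ over the scalars in $1+\varpi^{k-1}O$ is zero, because $g_{nn}$ is a unit on its support.

Put $\rho=\ov{\sigma_w}$, and suppose that $V_k$ has non-zero projection to $\rho$. Then $\rho$ has conductor exponent at most $k$, and its central character $\omega$ has conductor exponent at least $k$. The first exponent is never smaller than the second, with equality only if $\rho$ is induced from one character and an unramified representation. This proves the second assertion.

Now let $\rho=\theta\boxplus\rho_0$ with $\theta$ of conductor exponent $k$. Then $\theta$ and $\rho_0$ are unitary. The space $\rho^{K'}$ is spanned by $W'=\rho(d)W^{\rm new}$, where $W^{\rm new}$ is the newvector. By \cite{Mat},
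\[
W^{\rm new}(\diag(g,1))=|\det g|^{1/2}\,W^\circ_{\rho_0}(g)\,\mathbf 1_{O^{n-1}}(\text{last row of }g),
\]
where $W^\circ_{\rho_0}$ is the normalized spherical Whittaker function. Hence $|W'(1)|^2=q^{-(n-1)k}$. Moreover, $\|W'\|^2$ is a constant multiple of $L(1,\rho_0\times\rho_0^\vee)=(1-q^{-1})L(1,\sigma_\fkp,\Ad)$.

Any $\kappa\in\GL_n(O)$ with $z=\kappa_{nn}\in O^\times$ can be written as $uz\kappa'$, with $u$ integral, upper triangular and unipotent, and with $\kappa'\in K'$. Therefore $\int V_k\ov{W'}$ is a constant multiple of
\[
\ov{W'(1)}\int_{O^\times}\ov{\omega(z)}\,\psi_w(\varpi^{-k}z)\,dz .
\]
The Gauss integral has absolute value $q^{-k/2}$. The first assertion now follows from \eqref{eq:split}.
\end{proof}

\subsection{The resulting expansion}
From now on $\Phi_f$ is given by the vectors just constructed, and the root number of the family is $-1$. We write $\Phi$ for a $K$-finite vector of $\Pi_\infty$, and $J(\sigma_\infty,s;\Phi)$ for its archimedean weight. The notations $\Lambda(s,\Phi)$ and $\Lambda(s,\Phi^*)$ refer to the cusp form $\Phi\otimes\Phi_f$. For $\sigma\in\widetilde\CF_k$ put
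\[
a_k(\sigma)=C_2\,q^{-nk}\,\frac{L^T(\frac12,\Pi\times\sigma)}{L(1,\sigma,\Ad)},\qquad C_2=C_1\prod_{v\in T,\,v\nmid\infty}c_v .
\]
By (H1) and (H3) we have $a_k(\sigma)\geq0$. By the functional equation, $a_k(\sigma)=0$ for $\sigma\in\CF_k$. Proposition \ref{prop:spec} gives
\begin{equation}\label{eq:value}
M_k(0,\Phi)=\sum_{\sigma\in\widetilde\CF_k\setminus\CF_k}a_k(\sigma)\,J(\sigma_\infty,0;\Phi).
\end{equation}
The representations outside $\widetilde\CF_k$ contribute neither to the value nor to the derivative of $M_k$ at $s=0$.

\part{The archimedean correction term}

\section{The cohomological test vector}\label{s:arch}

In this section $\sigma$ denotes an irreducible generic unitary representation of $G_\infty$. Let $\fkg=\fkk\oplus\fks$ be the Cartan decomposition of the Lie algebra of $G_\infty$, equipped with the form $\Re\operatorname{tr}(XY)$. Let $\fkh$ be the Lie algebra of $H_\infty$.

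\subsection{The Hodge Laplacian}

\begin{lemma}\label{lem:infchar}
The representation $\sigma$ is determined by its infinitesimal character.
\end{lemma}

\begin{proof}
At each place $\sigma$ is of the form $\boxplus_iz^{x_i}\bar z^{y_i}$, with $x_i-y_i\in\BZ$ and $|\Re(x_i+y_i)|<1$. The infinitesimal character determines the multisets $\{x_i\}$ and $\{y_i\}$. Within a class modulo $\BZ$, we cannot have both $x_i-x_j\geq1$ and $y_i-y_j\geq1$. Hence the two multisets are matched in opposite order.
\end{proof}

For $v\mid\infty$, let $\xi_v$ and $\xi'_v$ be the irreducible algebraic representations of $\GL_{n+1}$ and $\GL_n$ with infinitesimal characters $(a_{v,i})$ and $(b_{v,j})$. Interlacing means that $\xi_v'$ occurs in $\xi_v$. Put
\[
E=\bigotimes_{v\mid\infty}\xi_v^\vee\otimes\ov{\xi_v},\qquad V=\bigotimes_{v\mid\infty}\xi_v'^{\vee}\otimes\ov{\xi'_v}.
\]
There is a $G_\infty$-equivariant surjection $E\to V$, and a non-zero $H_\infty$-invariant linear form $\lambda$ on $V$.

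For a $(\fkg,K)$-module $M$, let $C^\bullet(M)=\operatorname{Hom}_K(\wedge^\bullet\fks,M\otimes V)$. Let $(X_i)$ be an orthonormal basis of $\fks$. The differential of this complex and its formal adjoint are
\[
d=\sum_iX_i^*\wedge(X_i\otimes1+1\otimes X_i),\qquad\partial=\sum_i\iota(X_i)\,(-X_i\otimes1+1\otimes X_i).
\]
Both are functorial in $M$. By Kuga's lemma \cite[Ch. II, \S2]{BW}, the operator $d\partial+\partial d$ acts on $C^\bullet(\ov\sigma)$ by the scalar
\[
\Delta(\sigma)=\Omega(V)-\Omega(\ov\sigma),
\]
where $\Omega$ is the Casimir element of $\fkg$.

Let $\tau$ be the finite set of $K$-types occurring in $\wedge^\bullet\fks\otimes V^\vee$, and write $M[\tau]$ for the corresponding isotypic part of $M$. Suppose that $\ov\sigma[\tau]\neq0$. Then $C^\bullet(\ov\sigma)\neq0$, so $\Delta(\sigma)\geq0$ by unitarity. If $\Delta(\sigma)=0$, the complex has non-zero cohomology. Then $\sigma$ has the infinitesimal character of $\sigma_0$, by Wigner's lemma. With Lemma \ref{lem:infchar} we conclude that
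\begin{equation}\label{eq:pos}
\ov\sigma[\tau]\neq0\ \text{ and }\ \sigma\not\simeq\sigma_0\quad\Longrightarrow\quad\Delta(\sigma)>0 .
\end{equation}

\subsection{The vectors $\Phi_0$ and $\Phi_1$}

\begin{proposition}\label{prop:gauss}
There are vectors $\Phi_0,\Phi_1\in\Pi_\infty[\tau]$ with the following properties.
\begin{itemize}
\item[(i)] If $\sigma\not\simeq\sigma_0$ is relevant, then $J(\sigma,0;\Phi_0)=0$. If moreover $\ov\sigma[\tau]\neq0$, then
\[
\frac{d}{ds}\Big|_{s=0}J(\sigma,s;\Phi_0)=\frac{J(\sigma,0;\Phi_1)}{\Delta(\sigma)} .
\]
\item[(ii)] $J(\sigma_0,0;\Phi_0)=1$, and $\Lambda_\infty(0,\Phi_0)=\mu_\infty(\{\sigma_0\})>0$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $b=[F_0:\BQ]\,n(n+1)/2$. This is the lowest degree in which $\Pi_\infty\otimes E$ has relative Lie algebra cohomology for $\GL_{n+1}(F\otimes\BR)$, and that cohomology group has dimension one. Take a cocycle representing a generator, restrict it to $\wedge^b\fks$ and compose it with $E\to V$. We obtain a cocycle $\omega\in C^b(\Pi_\infty)$.

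The number $b$ is also the dimension of $\fkh\cap\fks$. Let $\mathbf e$ be a generator of $\wedge^b(\fkh\cap\fks)$, and let $\vartheta\in\fks^*$ be the differential of $\log|\det|_F$. We define
\[
\Phi_0=(1\otimes\lambda)\big(\omega(\mathbf e)\big),\qquad\Phi_1=(1\otimes\lambda)\big((\partial(\vartheta\wedge\omega))(\mathbf e)\big).
\]

(i) Let $\sigma$ be relevant. For $\alpha\in C^b(\ov\sigma)$ put $\langle\alpha\rangle=(\beta\otimes\lambda)(\alpha(\mathbf e))$. Since $\beta\otimes\lambda$ is $\fkh$-invariant, this linear form vanishes on coboundaries. We have $J(\sigma,s;\Phi_0)=\langle\pr_{\sigma,s}\omega\rangle$. Twisting a module by $|\det|_F^s$ adds $s\,\vartheta\wedge$ to the differential. Hence
\[
d(\pr_{\sigma,s}\omega)=s\cdot\pr_{\sigma,s}(\vartheta\wedge\omega).
\]
Applying Kuga's lemma to $\pr_{\sigma,s}\omega$, we obtain
\[
\Delta(\sigma)\,J(\sigma,s;\Phi_0)=s\,\big\langle\partial\,\pr_{\sigma,s}(\vartheta\wedge\omega)\big\rangle .
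\]
At $s=0$ the last bracket equals $J(\sigma,0;\Phi_1)$, because $\partial$ commutes with $\pr_{\sigma,0}$. If $\ov\sigma[\tau]\neq0$, both assertions follow from \eqref{eq:pos}. If $\ov\sigma[\tau]=0$, then $J(\sigma,s;\Phi_0)=0$ for all $s$.

(ii) We use two theorems of Sun. The first says that the Rankin--Selberg integral induces a non-zero pairing between the lowest cohomology groups of $\Pi_\infty\otimes E$ and of $\sigma_0\otimes V^\vee$ (the complex case of the main theorem of \cite{Sun1}). This pairing is the cup product with $\pr_{\sigma_0,0}\omega$. Hence $\pr_{\sigma_0,0}\omega$ has a non-zero class in $H^b(\fkg,K;\ov{\sigma_0}\otimes V)$. This is the highest non-zero cohomology group, and it has dimension one.

The second theorem says that there is an $(H_\infty,\chi)$-equivariant linear form on $\ov{\sigma_0}$ which, together with $\lambda$, induces a non-zero linear form on this highest cohomology group (the non-vanishing theorem for $(\GL_n(\BC),\GL_n(\BR))$ in \cite{Sun2}). Such a form is unique up to a scalar \cite{AG}, so we may take it to be $\beta$.

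Therefore $J(\sigma_0,0;\Phi_0)\neq0$, and we rescale $\omega$ to make it $1$. The value of $\Lambda_\infty(0,\Phi_0)$ follows from (i) and Lemma \ref{lem:planch}.
\end{proof}

\section{The correction term}\label{s:corr}

\subsection{The spectral measures}\label{ss:X}
Let $X$ be the set of irreducible generic unitary conjugate selfdual representations $\sigma\not\simeq\sigma_0$ of $G_\infty$ with $\ov\sigma[\tau]\neq0$ and with exponents at most $\frac12-\frac1{n^2+1}$ in absolute value. At each place such a representation is of the form $\boxplus_i(z/\bar z)^{m_i}(z\bar z)^{\nu_i}$. There are finitely many possibilities for the $m_i$, and the conditions on the $\nu_i$ are closed. We give $X$ the topology of these parameters, taken up to permutation.

The space $X$ is locally compact, and $\Delta$ is a continuous function on it. The representation $\sigma_0$ is not a limit of points of $X$. Indeed, its $m_i$ are distinct at each place, and then conjugate selfduality forces all $\nu_i$ to be $0$. Up to a bounded term, $\Delta$ is a positive definite quadratic form in the $\operatorname{Im}\nu_i$. Hence $\Delta$ is proper on $X$, and \eqref{eq:pos} gives a constant $c_0$ with
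\[
\Delta\geq c_0>0\quad\text{on }X .
\]

Let $\CV=U(\fkg)\Pi_\infty[\tau]$. For $\Phi\in\CV$ and $x\in X$, write $J_\Phi(x)=J(x,0;\Phi)$.

\begin{lemma}\label{lem:cont}
The functions $J_\Phi$ are continuous on $X$. For each $x\in X$ there are $D\in U(\fkg)$ and $\Phi\in\Pi_\infty[\tau]$ with $J_{D\Phi}(x)=1$.
\end{lemma}

\begin{proof}
In the compact picture of the principal series, choose a basis of the finitely many relevant $K$-types, and form its Jacquet integrals. These are holomorphic in $\nu$, and they satisfy the usual majorization locally uniformly in $\nu$, cf. \cite[\S2.5]{BP2}. Hence their Rankin--Selberg integrals, their values under $\beta$ and their Gram matrix are continuous for $|\Re\nu_i|<\frac12$. This proves the first assertion.

The map $\pr_{x,0}$ is non-zero, and $\ov x$ is irreducible. So it maps $\Pi_\infty[\tau]$ onto $\ov x[\tau]\neq0$, and it maps $\CV$ onto the space of $K$-finite vectors. The form $\beta$ does not vanish on this space.
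\end{proof}

Define a positive measure on $X$ by
\[
\nu_k=\sum_{\sigma\in\widetilde\CF_k,\ \sigma_\infty\in X}a_k(\sigma)\,\delta_{\sigma_\infty}.
\]
For $\Phi\in\CV$, the weight $J(\sigma_\infty,s;\Phi)$ vanishes unless $\ov{\sigma_\infty}[\tau]\neq0$. So (H2), \eqref{eq:value} and \eqref{eq:crude} give
\begin{equation}\label{eq:measure}
M_k(0,\Phi)=\int_XJ_\Phi\,d\nu_k,\qquad\int_X|J_\Phi|\,d\nu_k\ll_\Phi e^{Ak}.
\end{equation}

\begin{definition}
The \emph{correction term} is $R_k=\int_XJ_{\Phi_1}\,\Delta^{-1}\,d\nu_k$.
\end{definition}

\begin{theorem}\label{thm:corr}
There are $\delta>0$ and a constant $r$, depending only on the family and on the $\Pi_v$ for $v\in T$, such that $R_k=r\,\CL(1)+O(q^{-\delta k})$.
\end{theorem}

The proof occupies the rest of this section.

\subsection{The heat flow}
Let $\Omega_K=\sum_jY_j^2$, for a basis $(Y_j)$ of $\fkk$ which is orthonormal for the negative of the trace form. It acts by a scalar on each $K$-type. The element $\Omega+2\Omega_K=\sum X_i^2+\sum Y_j^2$ is a Laplacian on $G_\infty$; let $p_t$ be its heat kernel. We define an operator on $\Pi_\infty[\tau]$ by
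\[
e^{-t\Delta}=e^{-t\,\Omega(V)}\,e^{-2t\,\Omega_K}\,\Pi_\infty(p_t).
\]
Under $\pr_{x,0}$ it becomes multiplication by $e^{-t\Delta(x)}$.

We use the Sobolev norm fixed in \S\ref{s:geo}. The operator norm of $\Pi_\infty(g)$ grows at most exponentially with the distance from $g$ to $1$. The Gaussian bounds for $p_t$ and its derivatives \cite{Rob} therefore show that $e^{-t\Delta}$ is uniformly bounded for $t\leq1$, and that $De^{-\Delta}$ is bounded for every $D\in U(\fkg)$. By the semigroup property, there is $c_1>0$ with
\begin{equation}\label{eq:heat}
\|e^{-t\Delta}\Phi\|\ll e^{c_1t}\,\|\Phi\|,\qquad t\geq0,\quad\Phi\in\Pi_\infty[\tau].
\end{equation}

By a \emph{multiplier} we mean a finite sum $h=\sum_{i\geq1}z_ie^{-i\Delta}$, with $z_i$ in the center of $U(\fkg)$. It is a bounded operator on $\Pi_\infty[\tau]$. Under $\pr_{x,0}$ it becomes a scalar $h(x)$. These functions form a subalgebra of $C_0(X)$. It has no common zero, it is stable under complex conjugation by unitarity, and it separates points by Lemma \ref{lem:infchar}. By the Stone--Weierstrass theorem it is dense in $C_0(X)$.

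Let $h$ be a multiplier, of operator norm at most $B$, where $B\geq1$. We apply Proposition \ref{prop:geo} to the vector $De^{-\Delta}\,h^m\,e^{-(t-1)\Delta}\Phi$. By \eqref{eq:measure} and \eqref{eq:heat},
\begin{equation}\label{eq:key}
\int_XJ_{D\Phi}\,h^m\,e^{-t\Delta}\,d\nu_k\ll_{D,\Phi}B^m\,e^{c_1t},\qquad m\geq0,\quad t\geq1,
\end{equation}
uniformly for large $k$. It is important that $c_1$ does not depend on $D$, $\Phi$ or $h$.

\subsection{A bound for the absolute value}
We now use the positivity of $\nu_k$ to insert absolute values in \eqref{eq:key}. For a sequence $y_k\geq0$, we write $\gr(y_k)=\limsup_k\frac1k\log y_k$ for its growth rate.

\begin{proposition}\label{prop:laplace}
For every $\epsilon>0$ and every $\Phi\in\CV$,
\[
\gr\Big(\int_X|J_\Phi|\,e^{-\epsilon k\Delta}\,d\nu_k\Big)\leq-\epsilon c_0 .
\]
\end{proposition}

\begin{proof}
For $x\in X$ put $a(x)=\inf_{Y}\gr(\nu_k(Y))$, where $Y$ runs through the neighborhoods of $x$. The function $a$ is upper semi-continuous. By Lemma \ref{lem:cont} and \eqref{eq:measure}, it takes values in $[-\infty,A]$. Put
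\[
b_\epsilon=\sup_{x\in X}\big(a(x)-\epsilon\Delta(x)\big).
\]
We first show that, for every $\Phi\in\CV$,
\begin{equation}\label{eq:upper}
\gr\Big(\int_X|J_\Phi|\,e^{-\epsilon k\Delta}\,d\nu_k\Big)\leq b_\epsilon .
\end{equation}
Let $R>0$ and $b'>b_\epsilon$. Each point of $X$ has a neighborhood over which the integral has growth rate less than $b'$. Finitely many of these cover the compact set $\{\Delta\leq R\}$. By \eqref{eq:measure}, the integral over its complement has growth rate at most $A-\epsilon R$. Letting $R\to\infty$ and $b'\to b_\epsilon$ gives \eqref{eq:upper}.

Next we show that $b_\epsilon\leq c_1\epsilon$. We may assume $b_\epsilon>-\infty$. Since $\Delta$ is proper, the supremum is then attained at a point $x_1$. Choose $D$ and $\Phi$ as in Lemma \ref{lem:cont}, and write $f=J_{D\Phi}$, so that $f(x_1)=1$. Let $Y=\{\Re f>\frac12\}$. By density, there is a multiplier $h$ with
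\[
h\geq0\ \text{ on }X,\qquad h(x_1)>1,\qquad h\leq\tfrac12\ \text{ outside }Y;
\]
take the square of a suitable real-valued multiplier. Then $Y'=Y\cap\{h>1\}$ is a neighborhood of $x_1$. Since $\nu_k$ is positive,
\[
\frac12\int_{Y'}e^{-\epsilon k\Delta}\,d\nu_k\leq\Big|\int_Xf\,h^m\,e^{-\epsilon k\Delta}\,d\nu_k\Big|+2^{-m}\int_X|f|\,e^{-\epsilon k\Delta}\,d\nu_k .
\]
The left hand side has growth rate at least $a(x_1)-\epsilon\Delta(x_1)=b_\epsilon$. Take $m=\lfloor\epsilon'k\rfloor$ with $\epsilon'>0$. Then \eqref{eq:key} and \eqref{eq:upper} give
\[
b_\epsilon\leq\max\big(c_1\epsilon+\epsilon'\log B,\ b_\epsilon-\epsilon'\log2\big).
\]
So $b_\epsilon\leq c_1\epsilon+\epsilon'\log B$, and we let $\epsilon'\to0$.

We have shown that $a(x)\leq\epsilon(c_1+\Delta(x))$ for every $x\in X$ and every $\epsilon>0$. Hence $a\leq0$ on $X$. It follows that $b_\epsilon\leq-\epsilon c_0$, and \eqref{eq:upper} concludes the proof.
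\end{proof}

\subsection{Proof of Theorem \ref{thm:corr}}
Put $\Psi_t=e^{-t\Delta}\Phi_1$, and define
\[
m_k(t)=M_k(0,\Psi_t)=\int_XJ_{\Phi_1}\,e^{-t\Delta}\,d\nu_k,\qquad m(t)=\Lambda(0,\Psi_t)+\Lambda(0,\Psi_t^*).
\]
Then $R_k=\int_0^\infty m_k(t)\,dt$. By \eqref{eq:Lambda}, the quotient $m(t)/\CL(1)$ depends only on the family and on the $\Pi_v$ for $v\in T$.

Fix $\epsilon=(\log q)/(4c_1)$. By Proposition \ref{prop:geo} and \eqref{eq:heat},
\begin{equation}\label{eq:short}
m_k(t)-m(t)\ll q^{-k/4},\qquad t\leq\epsilon(k+1).
\end{equation}
By Proposition \ref{prop:laplace},
\begin{equation}\label{eq:long}
m_k(t)\ll e^{-\epsilon c_0k/2}\,e^{-c_0(t-\epsilon k)},\qquad t\geq\epsilon k .
\end{equation}
For a given large $t$, both estimates apply with $k=\lfloor t/\epsilon\rfloor$. Hence $m(t)$ decays exponentially. We define $r$ by $r\,\CL(1)=\int_0^\infty m(t)\,dt$. Then
\[
R_k-r\,\CL(1)=\int_0^{\epsilon k}\big(m_k(t)-m(t)\big)\,dt+\int_{\epsilon k}^\infty m_k(t)\,dt-\int_{\epsilon k}^\infty m(t)\,dt .
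\]
Each of the three terms decays exponentially in $k$: the first by \eqref{eq:short}, the second by \eqref{eq:long}, and the third by the decay of $m$. \qed

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}}\label{s:proof}

\subsection{Proof of Theorem \ref{thm:main}}
We compute the derivative $M_k'(0,\Phi_0)$ in two ways.

On the spectral side, only $\sigma\in\widetilde\CF_k$ contribute. For $\sigma\in\CF_k$ the $L$-function vanishes at the center, and the archimedean weight is $1$. For the other $\sigma$ the archimedean weight vanishes at $s=0$. It vanishes identically unless $\sigma_\infty\in X$, and then its derivative is given by Proposition \ref{prop:gauss}. Therefore
\begin{equation}\label{eq:spectral}
M_k'(0,\Phi_0)=C_2\,q^{-nk}\sum_{\sigma\in\CF_k}\frac{(L^T)'(\frac12,\Pi\times\sigma)}{L(1,\sigma,\Ad)}+R_k .
\end{equation}
For the same reasons, $M_k(0,\Phi_0)=0$ for all $k$. Proposition \ref{prop:geo} then shows that
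\[
\Lambda(0,\Phi_0^*)=-\Lambda(0,\Phi_0).
\]
By \eqref{eq:Lambda}, \S\ref{s:finite} and Proposition \ref{prop:gauss} (ii), we have $\Lambda(0,\Phi_0)=C_3\,\CL(1)$, where $C_3>0$ depends only on the family.

On the geometric side, Cauchy's formula allows us to differentiate Proposition \ref{prop:geo}. Using \eqref{eq:Lambda} for $\Phi_0$ and $\Phi_0^*$, we obtain
\begin{align*}
M_k'(0,\Phi_0)&=2(n+1)\log q^k\cdot\Lambda(0,\Phi_0)+\Lambda'(0,\Phi_0)-\Lambda'(0,\Phi_0^*)+O(q^{-k/2})\\
&=2C_3\,\CL(1)\Big((n+1)\log q^k+2\,\frac{\CL'(1)}{\CL(1)}+c'\Big)+O(q^{-k/2}).
\end{align*}
Here $2c'$ is the sum of the logarithmic derivatives at $s=0$ of the local integrals $\Lambda_v$ attached to $\Phi_0$ and $\Phi_0^*$, for $v\in T$.

We compare this with \eqref{eq:spectral} and insert Theorem \ref{thm:corr}. This gives the asserted formula, with
\[
C=\frac{2C_3}{C_2\,L^T(n+1,\eta^{n+1})},\qquad c=c'-\frac r{2C_3}-2(n+1)\,\frac{(L^T)'(n+1,\eta^{n+1})}{L^T(n+1,\eta^{n+1})}.
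\]
The constant $c$ is real, because all the other terms of the formula are real. \qed

\subsection{Proof of Corollary \ref{cor:main}}
A family of root number $-1$ exists by Lemma \ref{lem:sign}. For large $k$, the right hand side of Theorem \ref{thm:main} is positive. Since $L(1,\sigma,\Ad)>0$, some $\sigma\in\CF_k$ has $(L^T)'(\frac12,\Pi\times\sigma)>0$. The central value vanishes, and the local factors at $T$ are positive by \S\ref{ss:herm}. Hence $L'(\frac12,\Pi\times\sigma)>0$. \qed

\end{document}
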